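\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper,margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{maintheorem*}{Main Theorem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
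\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Frac}{Frac}

\title{K-stability of fibers and reduction modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(X,L)$ be a polarized complex manifold with finite automorphism group. We show that if $c_1(L)$ contains a K\"ahler metric of constant scalar curvature, then almost all reductions of $(X,L)$ to positive characteristic are uniformly K-stable, with a constant independent of the characteristic. More generally, for a smooth polarized family over any integral Noetherian scheme, the divisorial stability threshold of a general fiber is arbitrarily close to that of the geometric generic fiber. The proof rests on an estimate for the energy of measures that is uniform over all fibers. In positive characteristic it uses neither resolution of singularities nor Kodaira vanishing.
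\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Recall that a smooth polarized variety $(X,L)$ over an algebraically closed field is \emph{uniformly K-stable} if there is a constant $c>0$ such that
\begin{equation}\label{eq:uKs}
\DF\ \geq\ c\,(I-J)
\end{equation}
on all normal ample test configurations of $(X,L)$. Here $\DF$ is the Donaldson--Futaki invariant and $I-J$ is the minimum norm \cite{BHJ17}. Boucksom and Jonsson \cite{BJ23a} introduced a real number $\sigma(X,L)$, the \emph{divisorial stability threshold}, such that \eqref{eq:uKs} holds with $c=\sigma(X,L)$. Over $\C$, and when $\Aut(X,L)$ is finite, $\sigma(X,L)$ is positive exactly when $c_1(L)$ contains a K\"ahler metric of constant scalar curvature, or cscK metric \cite{Li22,BJ25,DZ25}.

The purpose of this paper is to show that such a metric forces the reductions of $(X,L)$ modulo almost all primes to be K-stable. A link between cscK metrics and the K-stability of reductions is part of the arithmetic form of the Yau--Tian--Donaldson conjecture proposed by Odaka \cite{Oda18}. It is not a formal matter. K-stability consists of infinitely many conditions, and test configurations in characteristic $p$ need not lift. A destabilizing one might exist for every $p$, with complexity growing with $p$, as the Frobenius map suggests. We rule this out.

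\begin{maintheorem*}[Theorem \ref{thm:main} and Corollary \ref{cor:csck}]
\leavevmode
\begin{enumerate}
\item Let $\cX\to S$ be a smooth projective morphism with geometrically connected fibers of positive dimension, where $S$ is an integral Noetherian scheme with generic point $\eta$. Let $L$ be relatively ample. For every $\eps>0$ there is a dense open set $U\subseteq S$ such that
\[
|\sigma(X_{\bar s},L)-\sigma(X_{\bar\eta},L)|<\eps\qquad\text{for all }s\in U.
\]
\item Let $(X,L)$ be a polarized complex manifold with $\Aut(X,L)$ finite, and suppose that $c_1(L)$ contains a cscK metric. Then there is a $c>0$ such that \eqref{eq:uKs} holds for every sufficiently general reduction of $(X,L)$ to positive characteristic.
\end{enumerate}
\end{maintheorem*}

In particular, if a pair $(X,L)$ as in (2) is defined over a number field, then it has uniformly K-stable reduction at all but finitely many primes. The base in (1) may have zero, positive or mixed characteristic, and no assumption is made on the canonical class.

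The closest earlier results on families are in characteristic zero. Blum and Liu proved that uniform K-stability is Zariski open for $\Q$-Fano varieties \cite{BL22}, using uniform approximations of the $\delta$-invariant that go back to \cite{BlJ20}. For general polarizations, the cscK locus in complex algebraic families was studied by Donaldson \cite{Don15} and Dervan \cite{Der25}. Related local invariants of klt singularities have recently been studied under reduction modulo $p$ in \cite{LP26,NV26}. Our contribution is the case of positive and mixed characteristic, for arbitrary polarizations. We only treat the passage between the generic fiber and a general one. We do not prove that stability of one arbitrary fiber implies stability of the generic fiber.

\subsection{Structure of the proof of the Main Theorem}
The threshold $\sigma$ is an infimum over probability measures $\mu$ on finite sets of divisorial valuations. It involves the entropy of $\mu$, its energy $\|\mu\|_L$, and the derivative of the energy with respect to $L$. Theorem \ref{thm:BJ}, due to Boucksom and Jonsson, lets us replace the derivative by a difference quotient. Three kinds of data are then still unbounded, and we deal with them in turn.
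\begin{enumerate}
\item The energy is a supremum over potentials of arbitrarily large degree. We show that potentials in one bounded family compute it up to $C/m$, with $C$ independent of the fiber (Theorem \ref{thm:uniform}). This is a form of Demailly approximation in which test ideals replace multiplier ideals, as in \cite{Mus13}.
\item A measure can have arbitrarily many atoms. Random sampling and the theorem of Vapnik and Chervonenkis reduce this to a bounded number (Proposition \ref{prop:sample}).
\item The atoms can lie on arbitrarily high birational models. We pass to an ultraproduct, as de Fernex and Musta\c{t}\u{a} did for log canonical thresholds \cite{dFM09}. The limit valuations need not be divisorial, and we approximate them by divisorial ones while controlling the log discrepancy (Theorem \ref{thm:approx}).
\end{enumerate}

\section{Preliminaries}

In this section $X$ is a connected smooth projective variety of dimension $n\geq1$ over an algebraically closed field $k$ of any characteristic.

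\subsection{Notation and log discrepancies}
We write line bundles additively. If $L$ is a $\Q$-line bundle, we fix a multiple of $L$ that is a line bundle, and $jL$ always denotes one of its powers when we take sections.

A \emph{valuation} is a real valuation of $k(X)$ that is trivial on $k$. It is \emph{divisorial} if it is trivial or has the form $c\ord_E$, where $c\in\Q_{>0}$ and $E$ is a prime divisor on a normal birational model of $X$. For a rational section $s$ of a line bundle, $v(s)$ is computed in a trivialization at the center of $v$. We write $\log|s|$ for the function $v\mapsto -v(s)$, and define $\log|\fb|$ for an ideal sheaf $\fb$ in the same way.

For $x=(x_1,\dots,x_n)\in (k(X)^\times)^n$, the form $\dlog x=\dlog x_1\wedge\dots\wedge\dlog x_n$ is a rational section of $K_X$. For any valuation $v$ we put
\begin{equation}\label{eq:A}
A(v)=\sup\{-v(\dlog x)\ :\ \dlog x\neq0\}.
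\end{equation}
This is an additive form of Temkin's K\"ahler seminorm \cite{Tem16}; see \cite{Can20} for another approach in positive characteristic. For $v=c\ord_E$ it is the usual log discrepancy. Indeed, $\dlog x$ has at most a simple pole along $E$. It has such a pole when $x_1$ is a uniformizer and $x_2,\dots,x_n$ lift a separating transcendence basis of $k(E)$. Since $X$ is smooth, $A(v)>0$ for every nontrivial divisorial $v$.

\subsection{Energy and divisorial stability}
We recall some material from \cite{BHJ17,BJ22}, which is valid in every characteristic. Let $L$ be an ample $\Q$-line bundle. Denote by $\cH(L)$ the set of functions
\begin{equation}\label{eq:FS}
\phi=\frac1j\max_l\,(\log|s_l|+a_l),
\end{equation}
where $a_l\in\Z$ and the finitely many nonzero sections $s_l\in H^0(X,jL)$ have no common zero. This set contains the rational constants and is closed under maxima. The supremum of $\phi$ is $\max_l a_l/j$.

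Suppose that $\phi\leq0$. Take the normalized blow-up of the ideal $\sum_l t^{-a_l}(s_l)$, which is cosupported on the fiber $t=0$ of $X\times\PP^1$. Let $Z$ be the exceptional Cartier divisor and put $D=-Z/j$. Then $L+D$ is nef over $\PP^1$, and one defines
\begin{equation}\label{eq:E}
E_L(\phi)=\frac{(L+D)^{n+1}}{(n+1)L^n}=\frac{1}{(n+1)L^n}\sum_{i=0}^n D\cdot(L+D)^i\cdot L^{n-i}.
\end{equation}
This number depends only on $\phi$ and is nondecreasing in $\phi$. It satisfies $E_L(\phi+c)=E_L(\phi)+c$, which extends it to all of $\cH(L)$.

A \emph{divisorial measure} is a probability measure $\mu$ on a finite set of divisorial valuations. Its \emph{entropy} and \emph{energy} are
\[
\Ent(\mu)=\int A\,d\mu,\qquad \|\mu\|_L=\sup_{\phi\in\cH(L)}\Big(E_L(\phi)-\int\phi\,d\mu\Big)\ \geq 0 .
\]
If all the valuations are multiplied by $c\in\Q_{>0}$, then both quantities are multiplied by $c$.

The next result is proved in \cite[\S2]{BJ23a} in characteristic zero. In general it is the trivially valued case of \cite[\S4]{BJ23b}; the orthogonality property needed there holds by \cite[\S8]{BJ22}.

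\begin{theorem}[Boucksom--Jonsson]\label{thm:BJ}
There are positive constants $\alpha_n,\eps_n,C_n$, depending only on $n$, with the following property. Let $\Theta$ be a $\Q$-line bundle, let $b>0$ be such that $bL\pm\Theta$ are nef, and let $\mu$ be a divisorial measure. Then the derivative $\nabla_\Theta\|\mu\|_L=\frac{d}{du}\big|_{u=0}\|\mu\|_{L+u\Theta}$ exists and has absolute value at most $C_nb\|\mu\|_L$. Moreover, for $b|u|\leq\eps_n$,
\[
\big|\,\|\mu\|_{L+u\Theta}-\|\mu\|_L-u\nabla_\Theta\|\mu\|_L\,\big|\leq C_n(b|u|)^{1+\alpha_n}\|\mu\|_L .
\]
\end{theorem}

\begin{definition}\cite{BJ23a}
Put $\beta(\mu)=\Ent(\mu)+\nabla_{K_X}\|\mu\|_L$. The \emph{divisorial stability threshold} is the real number
\[
\sigma(X,L)=\inf\big\{\beta(\mu)/\|\mu\|_L\ :\ \mu\text{ divisorial},\ \|\mu\|_L>0\big\}.
\]
\end{definition}

\begin{remark}\label{rem:tc}
A normal ample test configuration defines a function $\phi\in\cH(L)$ whose Monge--Amp\`ere measure $\mu$ is divisorial. One has $\|\mu\|_L=(I-J)(\phi)$, and $\nabla_{K_X}\|\mu\|_L$ is obtained by differentiating \eqref{eq:E} in the direction $K_X$ with $D$ fixed \cite{BJ22,BJ23b}. Hence $\beta(\mu)$ is the non-Archimedean Mabuchi functional of $\phi$, which is at most $\DF$ \cite[\S7]{BHJ17}. So \eqref{eq:uKs} holds with $c=\sigma(X,L)$, in every characteristic.
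\end{remark}

The following theorem is used only in Corollary \ref{cor:csck}.

\begin{theorem}\cite{Li22,BJ23a,BJ25,DZ25}\label{thm:YTD}
If $k=\C$ and $\Aut(X,L)$ is finite, then $c_1(L)$ contains a cscK metric if and only if $\sigma(X,L)>0$.
\end{theorem}

\subsection{Test ideals and multiplier ideals}
For a nonzero ideal sheaf $\fb$ and $c\in\Q_{>0}$, let $\cJ(\fb^c)$ denote the multiplier ideal if $k$ has characteristic zero, and the test ideal otherwise.

\begin{lemma}\label{lem:ideals}
Let $H$ be very ample and $L$ an ample $\Q$-line bundle.
\begin{enumerate}
\item For every divisorial $v$, we have $c\,v(\fb)-A(v)\leq v(\cJ(\fb^c))\leq c\,v(\fb)$.
\item If $c\ord_x(\fb)<1$ at a closed point $x$, then $\cJ(\fb^c)$ is trivial at $x$.
\item If $\fb\otimes\cO(jL)$ is globally generated, then so is $\cJ(\fb^{m/j})\otimes\cO(K_X+(n+1)H+mL)$.
\item If $0\neq s\in H^0(X,jL)$ and $v$ is divisorial, then $v(s)\leq j\,(L\cdot H^{n-1})\,A(v)$.
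\end{enumerate}
\end{lemma}

\begin{proof}
In characteristic zero, (1)--(3) follow from the definition, subadditivity and Nadel vanishing; see \cite[Chapter 9]{Laz04}. We recall the arguments in characteristic $p$ \cite{BMS08,Mus13}.

For $q=p^e\gg0$, the ideal $\cJ=\cJ(\fb^c)$ is the smallest one with $\fb^{\lceil c q\rceil}\subseteq\cJ^{[q]}$. This gives (2) and the upper bound in (1). Also, $\cJ\otimes\cO(K_X)$ is the image of $F^e_*(\fb^{\lceil cq\rceil}\otimes\cO(K_X))$ under the Cartier operator. If a form has order $a$ along $E$ as a logarithmic form, then its image has order at least $a/q$. This gives the lower bound in (1).

For (3), put $c=m/j$. Then $\cJ\otimes\cO(K_X+mL)$ is a quotient of a direct sum of copies of $F^e_*\cO(K_X+(qm-j\lceil cq\rceil)L)$. The coefficient of $L$ is bounded as $q$ grows. By Serre vanishing, this sheaf is $0$-regular for $q\gg0$ after twisting by $(n+1)H$.

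Finally, $s$ has multiplicity at most $j(L\cdot H^{n-1})$ at each point. So (4) follows from (1) and (2), applied to the ideal of $s$.
\end{proof}

\section{A uniform bound on the energy of fibers}

\begin{setting}\label{setting}
Let $S$ be a Noetherian scheme, and let $\cX\to S$ be a smooth projective morphism with geometrically connected fibers of dimension $n\geq 1$. Let $L$ be a relatively ample $\Q$-line bundle. Fix a relatively very ample $H$ such that $B=K_{\cX/S}+(n+1)H$ is relatively ample. Fix an integer $b$ such that $bL-H$, $bL-B$ and $bL\pm K_{\cX/S}$ are relatively ample. Fix upper bounds $d$ and $V$ for the numbers $L\cdot H^{n-1}$ and $L^n$ on the fibers. A line bundle and its restrictions to fibers are denoted by the same letter.
\end{setting}

\subsection{Potentials of bounded level}
Let $m$ be a large and divisible integer, and choose an integer $R=R(m)>2d(n+1)Vm^n$. Put
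\[
L_m=L+\tfrac1mB,\qquad \Lambda=[-R,0]\cap\tfrac1m\Z .
\]
We take $m$ so large that the direct image of $mL+B$ is locally free and commutes with base change. Let $h$ bound its rank.

For a geometric fiber $X$, let $\cF_m(X)\subseteq\cH(L_m)$ be the set of functions
\begin{equation}\label{eq:Fm}
\psi=\max\Big\{-R,\ \max_{\lambda\in\Lambda,\ 1\leq l\leq h}\big(\tfrac1m\log|s_{\lambda,l}|+\lambda\big)\Big\},\qquad s_{\lambda,l}\in H^0(X,mL+B),
\end{equation}
where zero sections are allowed. For a probability measure $\mu$ on a finite set of valuations, divisorial or not, put
\[
e_m(\mu)=\sup_{\psi\in\cF_m(X)}\Big(E_{L_m}(\psi)-\int\psi\,d\mu\Big).
\]

\begin{lemma}\label{lem:demailly}
Let $\phi\in\cH(L)$ satisfy $\sup\phi=0$ and $E_L(\phi)\geq-2d$. If $m\geq b$, then there is a $\psi\in\cF_m(X)$ such that $\phi\leq\psi\leq\phi+(A+1)/m$ on divisorial valuations.
\end{lemma}

\begin{proof}
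Write $\phi$ as in \eqref{eq:FS}. For $\lambda\in\Lambda$, let $\fb_\lambda$ be the ideal generated by those $s_l$ with $a_l/j>\lambda-1/m$. It is nonzero, because $\max_l a_l=0$. Put $\cJ_\lambda=\cJ(\fb_\lambda^{m/j})$.

We claim that $\cJ_{-R}=\cO_X$. If not, Lemma \ref{lem:ideals}(2) gives a closed point $x$ with $\ord_x\fb_{-R}\geq j/m$. Then
\[
\phi\leq\rho:=\max\{\tfrac1m\log|\fm_x|,\,-R\}.
\]
The function $\rho$ lies in $\cH(L)$, since $\fm_x\otimes\cO(H)$ is globally generated and $mL-H$ is ample. The ideal $\fm_x+(t^{mR})$ has multiplicity $mR$ at the point $(x,0)$. So \eqref{eq:E} gives
\[
E_L(\phi)\leq E_L(\rho)=-\frac{mR}{m^{n+1}(n+1)L^n}<-2d,
\]
which is a contradiction.

Now put $\psi=\max_{\lambda\in\Lambda}(\frac1m\log|\cJ_\lambda|+\lambda)$. By the claim, $\psi\geq-R$, so $\psi\in\cF_m(X)$ by Lemma \ref{lem:ideals}(3). By Lemma \ref{lem:ideals}(1),
\[
\tfrac1j\log|\fb_\lambda|+\lambda\ \leq\ \tfrac1m\log|\cJ_\lambda|+\lambda\ \leq\ \tfrac1j\log|\fb_\lambda|+\lambda+\tfrac Am\ \leq\ \phi+\tfrac{A+1}{m}.
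\]
This gives the upper bound for $\psi$. For the lower bound, consider one term $\frac1j(\log|s_l|+a_l)$ of $\phi$. If $a_l/j\leq-R$, it is at most $-R\leq\psi$. Otherwise choose $\lambda\in\Lambda$ with $\lambda-1/m<a_l/j\leq\lambda$, and use the first inequality above.
\end{proof}

\begin{theorem}\label{thm:uniform}
In Setting \ref{setting}, there is a constant $C$ such that
\[
\big|\,\|\mu\|_L-e_m(\mu)\,\big|\leq \frac Cm
\]
for all sufficiently large and divisible $m$, all geometric fibers $X$, and all divisorial measures $\mu$ on $X$ with $\Ent(\mu)\leq2$. Moreover, $\|\mu\|_L\leq2d$ for these $\mu$.
\end{theorem}

\begin{proof}
All implied constants in this proof depend only on the data of Setting \ref{setting}.

In the supremum that defines $\|\mu\|_L$, we may restrict to those $\phi$ with $\sup\phi=0$ and $E_L(\phi)\geq\int\phi\,d\mu$. By Lemma \ref{lem:ideals}(4), such a function satisfies $\phi\geq-dA$. Hence $0\geq E_L(\phi)\geq\int\phi\,d\mu\geq-2d$, and $\|\mu\|_L\leq2d$. Theorem \ref{thm:BJ}, with $\Theta=B$, now gives
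\[
e_m(\mu)\leq\|\mu\|_{L_m}\leq\|\mu\|_L+O(1/m).
\]

For the other inequality, take $\phi$ as above. It also lies in $\cH(L_m)$, with the same divisor $D$, since $B$ is ample. The divisor $-D$ is effective and supported over $t=0$. The classes $L+D$, $L$, $B$ and $bL-B$ are nef on its support. So the numbers $c_i=-D\cdot(L+D)^i\cdot L^{n-i}$ are nonnegative, and by \eqref{eq:E} their sum is at most $2d(n+1)V$. With $\theta=b/m$ we get
\begin{align*}
-D\cdot(L_m+D)^i\cdot L_m^{n-i}&\leq-D\cdot(L+D+\theta L)^i\cdot((1+\theta)L)^{n-i}\\
&\leq c_i+\big((1+\theta)^n-1\big)\max_lc_l .
\end{align*}
Since $L_m^n\geq L^n$, it follows that $E_{L_m}(\phi)\geq E_L(\phi)-O(1/m)$. Let $\psi$ be given by Lemma \ref{lem:demailly}. Then
\[
e_m(\mu)\geq E_{L_m}(\psi)-\int\psi\,d\mu\geq E_{L_m}(\phi)-\int\phi\,d\mu-\frac3m\geq E_L(\phi)-\int\phi\,d\mu-O(1/m).
\]
Take the supremum over $\phi$.
\end{proof}

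\begin{lemma}\label{lem:constructible}
Let $P\to S$ be the vector bundle that parametrizes the tuples $(s_{\lambda,l})$ in \eqref{eq:Fm}. Then $E_{L_m}(\psi)$ is a constructible function on $P$. In particular, it takes finitely many values.
\end{lemma}

\begin{proof}
The tuples define an ideal $(t^{mR})+\sum t^{-m\lambda}(s_{\lambda,l})$ on $\cX_P\times\PP^1$. Restrict it to an integral closed subscheme of $P$. By generic flatness, over a dense open subset its blow-up is flat and commutes with passage to fibers. There the intersection number in \eqref{eq:E}, which normalization does not affect, is constant. Conclude by Noetherian induction.
\end{proof}

\subsection{Measures with boundedly many atoms}
We use the following theorem of Vapnik and Chervonenkis \cite{VC71}. Suppose that a family of subsets of a finite probability space cuts out at most $Q(N)$ subsets of any $N$ points, where $Q$ is a polynomial. Draw $N$ points independently. Then the probability that the empirical measure of some member of the family differs from its measure by more than $\eps$ tends to zero as $N\to\infty$, at a rate that depends only on $Q$ and $\eps$.

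\begin{proposition}\label{prop:sample}
Given $m$ and $\eps>0$, there is an $N$ with the following property. For every geometric fiber $X$ and every divisorial measure $\mu$ on $X$ with $\Ent(\mu)\leq1$, there are divisorial valuations $v_1,\dots,v_N$ such that $\nu=\frac1N\sum_l\delta_{v_l}$ satisfies
\[
\Ent(\nu)\leq\Ent(\mu)+\eps\qquad\text{and}\qquad|e_m(\nu)-e_m(\mu)|\leq\eps .
\]
This can be arranged simultaneously for any fixed finite set of choices of $(L,m)$.
\end{proposition}

\begin{proof}
Put $W=H^0(X,mL+B)$. We first count the subsets of $N$ given valuations $v_l$ that are cut out by a condition $v(s)\geq a$, where $s\in W$ and $a$ is real. Each $v_l$ takes at most $h$ values on $W\setminus\{0\}$. So as $a$ varies, there are at most $Nh+1$ different tuples of subspaces $W_l=\{s:v_l(s)\geq a\}$. For a fixed tuple, the set $\{l:s\in W_l\}$ is determined by the intersection of the $W_l$ that contain $s$. This is an intersection of at most $h$ of the $W_l$. So there are at most $(Nh+1)(N+1)^h$ subsets in all.

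For $\psi\in\cF_m(X)$ and $0\leq c\leq R$, the set $\{\psi\leq-c\}$ is defined by at most $h|\Lambda|$ such conditions. The theorem above therefore applies to these sets, with a polynomial $Q$ that is independent of $X$ and $\mu$. Moreover,
\[
\int\psi\,d\mu=-\int_0^R\mu\{\psi\leq-c\}\,dc .
\]
Draw $v_1,\dots,v_N$ independently from $\mu$. With probability tending uniformly to $1$, we have $|\int\psi\,d\nu-\int\psi\,d\mu|\leq\eps$ for all $\psi\in\cF_m(X)$ and all of our choices of $(L,m)$. By Markov's inequality, $\Ent(\nu)>\Ent(\mu)+\eps$ has probability at most $1/(1+\eps)$. So a suitable sample exists when $N$ is large.
\end{proof}

\section{Approximation by divisorial valuations}

In this section $X$ is again a single smooth projective variety over an algebraically closed field $k$, and $K=k(X)$. We prove the following.

\begin{theorem}\label{thm:approx}
Let $v$ be a valuation with $A(v)<\infty$, let $M_1,\dots,M_r$ be line bundles, and let $\eps>0$. Then there is a divisorial valuation $w$ such that $A(w)\leq A(v)+\eps$ and $|w(s)-v(s)|\leq\eps$ for every nonzero global section $s$ of every $M_l$.
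\end{theorem}

In characteristic zero one would normally use retractions onto dual complexes of log resolutions. We instead pass from a valuation to the Gauss point of a polydisc around it, in the spirit of Dwork's generic discs.

\subsection{Taylor expansions}
Suppose that $\dlog x\neq0$, so that $x$ is a separating transcendence basis of $K/k$. There is a unique $k$-algebra map
\[
\tau:K\to K[[T_1,\dots,T_n]]\quad\text{with}\quad\tau(x_i)=x_i(1+T_i),\quad\tau(f)|_{T=0}=f .
\]
Write $\tau(f)=\sum_\gamma (D^\gamma f)T^\gamma$, and put $D_i=x_i\,\partial/\partial x_i$.

\begin{lemma}\label{lem:hasse}
If $A(v)<\infty$ and $\delta>0$, then $x$ can be chosen so that $v(D^\gamma f)\geq v(f)-\delta|\gamma|$ for all $f\in K$ and all $\gamma$.
\end{lemma}

\begin{proof}
Let $\theta>0$, and choose $x$ with $-v(\dlog x)\geq A(v)-\theta$. Replacing $x_i$ by $f\in K^\times$ multiplies $\dlog x$ by $D_if/f$. So \eqref{eq:A} gives $v(D_if)\geq v(f)-\theta$. In characteristic zero we have $D^\gamma=\prod_i\binom{D_i}{\gamma_i}$, and we may take $\theta=\delta$.

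In characteristic $p$, for each $q=p^e$ we can write uniquely $f=\sum_{0\leq\alpha_i<q}f_\alpha^qx^\alpha$. We claim that
\begin{equation}\label{eq:orth}
v(f_\alpha^qx^\alpha)\geq v(f)-n(q-1)\theta .
\end{equation}
For $q=p$, this holds because the projection onto $K^px^\alpha$ is the operator $\prod_i(1-(D_i-\alpha_i)^{p-1})$. To pass from $q$ to $pq$, apply the case $q=p$ to each $f_\alpha$. This adds $qn(p-1)\theta$ to the loss, which proves the claim.

Given $\gamma\neq0$, let $q$ be the least power of $p$ that exceeds every $\gamma_i$. Then $q\leq p|\gamma|$ and $D^\gamma f=\sum_\alpha\binom\alpha\gamma f_\alpha^qx^\alpha$. By \eqref{eq:orth}, we may take $\theta=\delta/(np)$.
\end{proof}

Fix $v$, a rational number $\delta>0$, and $x$ as in Lemma \ref{lem:hasse}. For a valuation $u$, let $\cT_u$ be the ring of series $\sum c_\gamma T^\gamma$ over the completion of $(K,u)$ such that $u(c_\gamma)+2\delta|\gamma|\to\infty$. It is complete for the Gauss valuation
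\[
\hat u\Big(\sum c_\gamma T^\gamma\Big)=\min_\gamma\big(u(c_\gamma)+2\delta|\gamma|\big).
\]
A \emph{neighborhood} of $v$ means a neighborhood in the topology of pointwise convergence on $K^\times$.

\begin{lemma}\label{lem:newton}
Let $f\in K^\times$. For all $u$ in some neighborhood of $v$, we have $\tau(f)\in\cT_u$ and $\hat u(\tau(f)-f)>u(f)$.
\end{lemma}

\begin{proof}
For $u=v$ this holds for every $f$, by Lemma \ref{lem:hasse}. Choose a polynomial $P$ over $k$ with $P(x,f)=0$ and $g:=\partial_YP(x,f)\neq0$. Let $F\in K[T]$ be a truncation of $\tau(f)$, and write
\[
P(\tau(x),F+Z)=\sum_lq_lZ^l,\qquad q_l\in K[T].
\]
As the order of truncation grows, the $q_l$ converge in $\cT_v$, with $q_0\to0$ and $q_1\to\tau(g)$. So we can choose real numbers $a$ and $c$, and then $F$, such that the following inequalities hold for $u=v$:
\begin{gather*}
\hat u(q_l)>-a\quad(l\geq2),\qquad c>\max\{0,\ u(f),\ u(g)+a\},\\
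\hat u(q_0)>u(g)+c,\qquad\hat u(q_1-g)>u(g),\qquad\hat u(F-f)>u(f).
\end{gather*}
They involve finitely many elements of $K$, so they hold on a neighborhood of $v$.

For such $u$, the element $q_1$ is a unit of $\cT_u$, and $q_0|_{T=0}=0$. The map
\[
Z\mapsto-q_1^{-1}\Big(q_0+\sum_{l\geq2}q_lZ^l\Big)
\]
is a contraction of the complete set $\{Z\in\cT_u:Z|_{T=0}=0,\ \hat u(Z)\geq c\}$. Its fixed point gives a root $F+Z$ of $P(\tau(x),Y)$ with constant term $f$. Since $g\neq0$, there is only one such formal power series. Thus $\tau(f)=F+Z$, and both assertions follow.
\end{proof}

\subsection{Proof of the approximation theorem}
We first approximate $v$ without regard to the log discrepancy.

\begin{lemma}\label{lem:dense}
Let $U\subseteq X$ be an affine open set that contains the center of $v$, and let $W\subseteq\cO(U)$ be a finite-dimensional subspace. Every neighborhood of $v$ contains a divisorial valuation $u$, centered on $U$, such that $|u-v|\leq\delta$ on $W\setminus\{0\}$.
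\end{lemma}

\begin{proof}
Choose a basis $f_l$ of $W$ that is \emph{adapted} to $v$, meaning that $v(\sum c_lf_l)=\min_{c_l\neq0}v(f_l)$. Let $\Sigma\subseteq K^\times$ be a finite set that contains this basis, generators of $\cO(U)$, and the elements that define the neighborhood.

The locus where all elements of $\Sigma$ have the same value as at $v$ is an affinoid domain of pure dimension $n$ in the Berkovich analytification of $\Spec k[\Sigma,\Sigma^{-1}]$. Its Shilov boundary is finite and consists of Abhyankar valuations $u_1,\dots,u_r$ of $K$; see \cite[\S2.4]{Ber90} and \cite[\S2]{Poi13}. By definition, $\min_iu_i\leq v$ on $k[\Sigma,\Sigma^{-1}]$.

Each $u_i$ is at least $v$ on $W$, by the choice of basis. Suppose that for every $i$ there were a nonzero $s_i\in W$ with $u_i(s_i)>v(s_i)$. Then every $u_i$ would exceed $v$ on the product $s_1\cdots s_r$, which is impossible. So one of them, say $u_1$, agrees with $v$ on $W$ as well as on $\Sigma$.

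If $u_1$ is trivial, we are done. Otherwise, by \cite[Theorem 1.1]{KK05}, $u_1$ is a monomial valuation in a regular system of parameters of a regular local ring $\cO\supseteq\cO(U)$, essentially of finite type over $k$ and with fraction field $K$. Replace its weights by nearby positive rational numbers. For any $\theta>0$, this gives a divisorial $u$ with $|u-u_1|\leq\theta u_1$ on $\cO\setminus\{0\}$. Since $u_1$ is bounded on $W\setminus\{0\}$, a small $\theta$ works.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
Take a rational $\delta>0$ with $(2n+1)\delta\leq\eps$, and take $x$ as in Lemma \ref{lem:hasse}. Choose an affine neighborhood $U$ of the center of $v$ on which the $M_l$ are trivial and $K_X$ has a generator $\omega$. Let $W\subseteq\cO(U)$ be the span of all global sections of the $M_l$. Let $\Sigma\subseteq K^\times$ be a finite set that contains generators of $\cO(U)$, a basis of $W$ adapted to $v$, and $\omega/\dlog x$.

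By Lemmas \ref{lem:newton} and \ref{lem:dense}, there is a divisorial $u$ centered on $U$ such that $|u-v|\leq\delta$ on $\Sigma$ and on $W\setminus\{0\}$, and such that the conclusion of Lemma \ref{lem:newton} holds for all $f\in\Sigma$. Then $\tau(k[\Sigma])\subseteq\cT_u$, so $\tau(K)\subseteq\Frac\cT_u$. Define
\[
w=\hat u\circ\tau .
\]

The valuation $w$ is divisorial. Indeed, $\hat u$ is divisorial on $K(T)$, because $u$ is divisorial and $\delta$ is rational. It is then divisorial on the compositum of $K(T)$ and $\tau(K)$, which is a finite extension of $K(T)$. By Abhyankar's inequality, it is divisorial on the subfield $\tau(K)$.

We have $w=u$ on $\Sigma$, so $w$ is centered on $U$. Since $\Sigma$ contains an adapted basis, $w\geq v-\delta$ on $W$. Looking at the constant term of $\tau(f)$ gives $w\leq u\leq v+\delta$ on $W$.

Finally, $\tau(D_if)=(1+T_i)\,\partial\tau(f)/\partial T_i$. So $w(D_if)\geq w(f)-2\delta$ for $f\in k[\Sigma]$, and by the quotient rule for all $f\in K$. For any $y\in(K^\times)^n$ we have $\dlog y=\det(D_iy_l/y_l)\,\dlog x$. Therefore
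\[
A(w)=\sup_yw(\omega/\dlog y)\leq w(\omega/\dlog x)+2n\delta\leq A(v)+(2n+1)\delta .\qedhere
\]
\end{proof}

\section{Spreading out K-stability}

We now prove the Main Theorem in the following form.

\begin{theorem}\label{thm:main}
In Setting \ref{setting}, the following hold.
\begin{enumerate}
\item The threshold $\sigma(X_{\bar s},L)$ depends only on the image $s\in S$ of the geometric point $\bar s$. We denote it by $\sigma(s)$.
\item If $S$ is integral with generic point $\eta$ and $\eps>0$, then $|\sigma(s)-\sigma(\eta)|<\eps$ on a dense open subset of $S$.
\item If $\sigma(s)>0$ at all points of residue characteristic zero, then there is an $N$ such that $\sigma(s)\geq1/N$ at all points of residue characteristic zero or greater than $N$.
\end{enumerate}
\end{theorem}

\subsection{The threshold of an ultraproduct}
Assume that $S$ is affine. Let $\Spec k_i\to S$, for $i\in I$, be geometric points, with fibers $X_i$. Let $\cU$ be an ultrafilter on $I$. Limits and the phrase ``almost all'' refer to $\cU$. The ultraproduct $k=\prod k_i/\cU$ is algebraically closed and defines a geometric point of $S$. Let $X$ be its fiber.

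A section of a line bundle, a rational function or a birational model of $X$ is given by finitely many elements of $k$. It therefore defines a corresponding object on almost all $X_i$, which we mark with the index $i$. By \L o\'s's theorem, polynomial identities and constructible properties hold over $k$ if and only if they hold for almost all $i$. For $m$ large and divisible, $H^0(X,mL+B)$ is the ultraproduct of the spaces $H^0(X_i,mL+B)$.

For valuations $v_i$ on $X_i$ and $v$ on $X$, write $v_i\to v$ if $\lim v_i(f_i)=v(f)$ for all $f\in k(X)^\times$. The same then holds for rational sections $s$ of line bundles that come from $\cX$. Indeed, if the bundle is generated by sections $g_l$, then $v(s)=\max_lv(s/g_l)$. Every line bundle is a difference of two such bundles.

\begin{lemma}\label{lem:limits}
\leavevmode
\begin{enumerate}
\item If the $v_i$ are divisorial and $A(v_i)$ is bounded, then $v_i\to v$ for a valuation $v$ with $A(v)\leq\lim A(v_i)$.
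\item If $v$ is divisorial, then there are divisorial $v_i\to v$ with $A(v_i)=A(v)$ for almost all $i$.
\item Let $\nu_i=\sum_{l=1}^Nc_l\delta_{v_{l,i}}$ and $\nu=\sum_{l=1}^Nc_l\delta_{v_l}$ be probability measures with $v_{l,i}\to v_l$ for each $l$. Then $\lim e_m(\nu_i)=e_m(\nu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Any $f\in k(X)^\times$ is a ratio of two sections of some $jL$. By Lemma \ref{lem:ideals}(4), the limit $v(f)=\lim v_i(f_i)$ is finite. It defines a valuation. If $\dlog x\neq0$, then $-v(\dlog x)$ is the limit of the corresponding numbers on the $X_i$, and these are at most $A(v_i)$.

(2) We may assume that $v=c\ord_E$, where $E=\{\pi=0\}$ is a prime divisor on a smooth affine variety $Y$ with a birational morphism to $X$. Smoothness, integrality and birationality are constructible properties. So for almost all $i$ we get a prime divisor $E_i$ on a smooth model $Y_i$ of $X_i$. Put $v_i=c\ord_{E_i}$. Each $f\in k(X)^\times$ has the form $\pi^ag/g'$, where $g$ and $g'$ are regular and do not vanish identically on $E$. This persists for almost all $i$, so $v_i\to v$. The same argument, applied to the Jacobian of $Y\to X$, gives $A(v_i)=A(v)$.

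(3) Elements $\psi\in\cF_m(X)$ and families $\psi_i\in\cF_m(X_i)$ correspond to one another through the sections in \eqref{eq:Fm}. For corresponding functions, $\lim\int\psi_i\,d\nu_i=\int\psi\,d\nu$. By Lemma \ref{lem:constructible}, $E_{L_m}(\psi_i)=E_{L_m}(\psi)$ for almost all $i$. Apply this first to a nearly optimal $\psi$, and then to nearly optimal $\psi_i$.
\end{proof}

\begin{proposition}\label{prop:los}
We have $\sigma(X,L)=\lim\sigma(X_i,L)$.
\end{proposition}

\begin{proof}
Fix $\theta>0$. By Theorem \ref{thm:BJ} and the bound $\|\mu\|_L\leq2d$, there is a small rational $u>0$ with the following property. The bundle $L'=L+uK_{\cX/S}$ is relatively ample, and
\begin{equation}\label{eq:quotient}
\Big|\beta(\mu)-\Ent(\mu)-\frac{\|\mu\|_{L'}-\|\mu\|_L}{u}\Big|\leq\theta
\end{equation}
for all divisorial measures of entropy at most $2$ on all geometric fibers. We apply the results of Section 3, and Lemma \ref{lem:limits}(3), to both $L$ and $L'$.

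We first show that $\lim\sigma(X_i,L)\leq\sigma(X,L)$. Let $\mu$ be a divisorial measure on $X$ of positive energy, scaled so that $\Ent(\mu)\leq1$. Applying Lemma \ref{lem:limits}(2) to its atoms gives divisorial measures $\mu_i$ of the same entropy. By Lemma \ref{lem:limits}(3) and Theorem \ref{thm:uniform}, letting $m\to\infty$, we have $\lim\|\mu_i\|_M=\|\mu\|_M$ for $M=L,L'$. The $\mu_i$ do not depend on $\theta$, so \eqref{eq:quotient} gives $\lim\beta(\mu_i)=\beta(\mu)$. Thus $\lim\sigma(X_i,L)\leq\beta(\mu)/\|\mu\|_L$, as required.

Conversely, let $c>\lim\sigma(X_i,L)$. For almost all $i$, choose $\mu_i$ with $\beta(\mu_i)<c\|\mu_i\|_L$ and $\|\mu_i\|_L>0$. Scale it so that $1/2\leq\Ent(\mu_i)\leq1$. By Theorem \ref{thm:BJ},
\[
1/2\leq\Ent(\mu_i)\leq(|c|+C_nb)\|\mu_i\|_L .
\]
So $a:=\lim\|\mu_i\|_L$ is positive. It does not depend on $\theta$.

Let $0<\eps<1/2$. Choose $m$ so that the error in Theorem \ref{thm:uniform} is at most $\eps$ for both $L$ and $L'$. We change the measures in three steps.
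\begin{itemize}
\item By Proposition \ref{prop:sample}, replace $\mu_i$ by $\nu_i=\frac1N\sum_l\delta_{v_{l,i}}$, where $N$ is independent of $i$. The entropy grows by at most $\eps$, and $e_m$ changes by at most $\eps$.
\item Since $A(v_{l,i})\leq2N$, Lemma \ref{lem:limits}(1) gives limits $v_{l,i}\to v_l$. The measure $\nu=\frac1N\sum_l\delta_{v_l}$ on $X$ satisfies $\int A\,d\nu\leq\lim\Ent(\nu_i)$. By Lemma \ref{lem:limits}(3), $e_m(\nu)=\lim e_m(\nu_i)$.
\item Apply Theorem \ref{thm:approx} to each $v_l$ and to the bundles $mL+B$ and $mL'+B$. This gives a divisorial measure $\mu$ on $X$ with $\Ent(\mu)\leq\int A\,d\nu+\eps$. By \eqref{eq:Fm}, we have $|e_m(\mu)-e_m(\nu)|\leq\eps$.
\end{itemize}
The assertions about $e_m$ hold for both polarizations. We have $\Ent(\mu)\leq\lim\Ent(\mu_i)+2\eps\leq2$. So Theorem \ref{thm:uniform} applies to $\mu$ as well as to the $\mu_i$, and it gives
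\[
\big|\,\|\mu\|_M-\lim\|\mu_i\|_M\big|\leq4\eps\qquad\text{for }M=L,L' .
\]
By \eqref{eq:quotient}, we obtain
\[
\beta(\mu)\leq ca+2\theta+2\eps+8\eps/u,\qquad\big|\,\|\mu\|_L-a\big|\leq4\eps .
\]
Letting $\eps\to0$ gives $\sigma(X,L)\leq c+2\theta/a$. Letting $\theta\to0$ gives $\sigma(X,L)\leq c$.
\end{proof}

\subsection{Proof of the spreading out theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $S$ has a finite affine cover, we may assume that it is affine.

(1) By Proposition \ref{prop:los}, the threshold does not change when the ground field is replaced by an ultrapower. Let $k$ and $k'$ be algebraically closed extensions of $\kappa(s)$. Take a regular ultrafilter on a set $I$ with $|I|\geq|k|,|k'|$. Both ultrapowers are algebraically closed fields of cardinality $2^{|I|}>|\kappa(s)|$. They are therefore isomorphic over $\kappa(s)$.

(2) Suppose that the set $I=\{s:|\sigma(s)-\sigma(\eta)|\geq\eps\}$ is Zariski dense. Choose an ultrafilter on $I$ that contains $I\cap U$ for every dense open set $U$. Every nonzero regular function on $S$ is nonzero at almost all $s\in I$. So the ultraproduct of the geometric points $\bar s$ lies over $\eta$. By (1) and Proposition \ref{prop:los}, $\sigma(\eta)=\lim\sigma(s)$. This contradicts the definition of $I$.

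(3) Otherwise, for every $N$ there is a point $s_N$ of residue characteristic zero or greater than $N$ with $\sigma(s_N)<1/N$. A nonprincipal ultraproduct of these points has characteristic zero. Its threshold is at most $0$ by Proposition \ref{prop:los}, contrary to the hypothesis.
\end{proof}

\begin{corollary}\label{cor:csck}
Let $(X,L)$ be a polarized complex manifold with $\Aut(X,L)$ finite. Let $\cX\to S$ be a smooth polarized model of it over the spectrum of a finitely generated subring of $\C$. The following are equivalent.
\begin{enumerate}
\item The class $c_1(L)$ contains a cscK metric.
\item There is a $c>0$ such that $\sigma(X_{\bar s},L)\geq c$ for all $s$ in a dense open set $U\subseteq S$.
\item There is a $c>0$ such that $\sigma(X_{\bar s},L)\geq c$ for a Zariski dense set of closed points $s\in S$.
\end{enumerate}
For $c$ and $U$ as in (2), we have $\DF\geq c\,(I-J)$ on every normal ample test configuration of every fiber $(X_{\bar s},L)$ with $s\in U$. Any $c<\sigma(X,L)$ is allowed, for a suitable $U$.
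\end{corollary}

\begin{proof}
The geometric point $\Spec\C\to S$ lies over the generic point $\eta$. So $\sigma(X,L)=\sigma(\eta)$ by Theorem \ref{thm:main}(1). The closed points are dense in $S$. By Theorem \ref{thm:main}(2), each of (2) and (3) is therefore equivalent to $\sigma(\eta)>0$, and any positive $c<\sigma(\eta)$ works in (2). By Theorem \ref{thm:YTD}, $\sigma(\eta)>0$ is equivalent to (1). The assertion about test configurations follows from Remark \ref{rem:tc}.
\end{proof}

\end{document}
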